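\documentclass[10pt,a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\flow}{\mathcal{P}}
\newcommand{\wflow}{\widehat{\mathcal{P}}}
\newcommand{\guides}{\mathcal{Q}}
\newcommand{\core}{\mathrm{core}}
\newcommand{\jump}{\mathrm{jump}}
\newcommand{\thin}{\mathrm{thin}}

\title{A short proof of directed flow-augmentation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof of the directed flow-augmentation theorem of Kim, Kratsch,
Pilipczuk, and Wahlstr\"om, with a better bound. Given a directed graph $G$,
terminals $s$ and $t$, and an integer $k$, one can sample in time
$k^{\Oh(1)}(|V(G)|+|E(G)|)$ a set of arcs whose addition turns any fixed minimal
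$st$-cut of size at most $k$ into a \emph{minimum} one with probability
$2^{-\Oh(k\log k)}$. The earlier bound was $2^{-\Oh(k^4\log k)}$.

The algorithm is a single loop with at most $2k$ rounds, and the only graph theory
its analysis needs is the augmenting path theorem. The same argument gives the
deterministic version and the version for star cuts and witnessing flows.
\end{abstract}

\section{Introduction}

The minimum $st$-cuts of a directed graph are all described by one residual
network, which makes it easy to optimize over them. Solutions to graph separation
problems, however, are often only \emph{minimal} cuts. Kim, Kratsch, Pilipczuk, and
Wahlstr\"om~\cite{KKPW1} bridged this gap with \emph{flow-augmentation}. They showed
how to add random arcs of infinite capacity so that an unknown minimal cut of size
at most $k$ becomes minimum with probability $2^{-\Oh(k^4\log k)}$. This settled the
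parameterized complexity of \textsc{Chain SAT} and \textsc{Weighted Directed
Feedback Vertex Set}~\cite{KKPW1}, and later of several other
problems~\cite{KKPW3,Hatzel,weighted}.

Their proof is long. It runs a recursion on the pattern of residual reachability
between flow paths, treats short and long sequences of minimum cuts separately, and
in the latter case glues together the outputs of many recursive calls. The same
authors found a simpler proof, with probability $2^{-\Oh(k\log k)}$ and linear
dependence on the graph size, for undirected graphs~\cite{KKPW2}.

We give a proof for directed graphs that needs no recursion and attains the bounds of
the undirected case. Throughout, $n=|V(G)|$, $m=|E(G)|$, and $G+A$ is obtained from
$G$ by adding the pairs in $A$ as arcs of infinite capacity.

\begin{theorem}\label{thm:main}
Given a directed graph $G$, distinct vertices $s,t$, and an integer $k\ge1$, one can
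sample in time $k^{\Oh(1)}(n+m)$ a set $A\subseteq V(G)\times V(G)$ with the
following property. Each minimal $st$-cut of $G$ of size at most $k$ is a minimum
$st$-cut of $G+A$ with probability at least $(48k^3)^{-2k}=2^{-\Oh(k\log k)}$.
\end{theorem}

The running time is polynomial, as we may assume $k\le m$. The deterministic
counterpart improves in the same way.

\begin{theorem}\label{thm:det}
Given $G,s,t,k$ as above, one can list $2^{\Oh(k\log k)}(\log n)^{\Oh(k)}$ sets
$A\subseteq V(G)\times V(G)$, in total time $2^{\Oh(k\log k)}(\log n)^{\Oh(k)}(n+m)$,
so that each minimal $st$-cut of $G$ of size at most $k$ is a minimum $st$-cut of
$G+A$ for some listed $A$.
\end{theorem}

Since $(\ln n)^r\le r!\cdot n$ for every positive integer $r$, this running time is
at most $2^{\Oh(k\log k)}\,n(n+m)$.

\paragraph{Idea of the proof}
Let $S$ and $T$ be the two sides of the unknown cut $Z$. We keep a few sequences of
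vertices, called \emph{guides}. Each guide starts in $S$ and stays there up to some
unknown position. Consider everything that these initial parts reach in the residual
network. If they reach a vertex from which some flow path stays in $T$, we can
increase the flow, by a set of arcs that does not depend on the unknown position. If
their reach along some flow path ends on an arc inside $S$, a random subsequence of
that path is a guide that stays in $S$ up to a new arc of $Z$. Each of these two
steps can happen at most $k$ times, and when neither applies, $Z$ is minimum.

\paragraph{Applications}
The new bounds can be substituted wherever flow-augmentation is used as a black box.
For example, \textsc{Weighted $st$-Cut} asks for an $st$-cut with at most $k$ arcs
and total weight at most $W$ in a directed graph with positive integer arc weights.
It was solved in~\cite{KKPW1} with parameter dependence $2^{\Oh(k^4\log k)}$.

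\begin{corollary}\label{cor:weighted}
\textsc{Weighted $st$-Cut} has a deterministic algorithm with running time
$2^{\Oh(k\log k)}$ times a polynomial in the input size.
\end{corollary}

\paragraph{Earlier and related work}
The closest work is~\cite{KKPW1}. We use none of its lemmas, but we borrow its
definitions (star cuts, cores, compatibility, witnessing flows) and several ideas:
looking at the last residually reachable vertex of a flow path, slicing the graph by
nested minimum cuts so that $Z$ affects few slices, and sampling slices with
probability about $1/k$. Measuring progress by the flow value is familiar from
algorithms based on important separators~\cite{Marx,CLL}. The sampling is a form of
color-coding and random separation~\cite{AYZ,CCC}, and we derandomize it by the
classical device of hashing modulo small primes~\cite{FKS}. The new ingredients are
the guides, the two operations on them, and the case distinction of
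Lemma~\ref{lem:cases}.

We know of no other proof of the directed theorem, and recent
applications~\cite{ASW,Kundu} use the bound of~\cite{KKPW1}.\footnote{The probability
$2^{-\Oh(k\log k)}$ is quoted for directed graphs in~\cite[Proposition~5]{Banik} as a
known result. To our knowledge it had been proved only for undirected graphs.}

\section{Preliminaries}

\subsection{Cuts, flows, and residual networks}

Graphs may have loops and parallel arcs, and each arc has capacity $1$ (a \emph{unit
arc}) or $+\infty$. Paths are simple, and $P[u,v]$ is the subpath of $P$ from $u$ to
$v$. An arc \emph{leaves} a vertex set $X$ if its tail is in $X$ and its head is not.
We write $\delta_G^+(X)$ for the set of such arcs, and $[n]$ for $\{1,\dots,n\}$.

An \emph{$st$-cut} is a set of unit arcs that meets every path from $s$ to $t$. It is
\emph{minimal} if it is inclusion-wise minimal, and \emph{minimum} if it has the
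smallest size. An \emph{$st$-flow} is a collection $\flow$ of paths from $s$ to $t$
that uses each unit arc at most once. Its value is $|\flow|$, and $\lambda_G$ denotes
the maximum value. As in~\cite{KKPW1}, if $\lambda_G=+\infty$, then a flow containing
a path without unit arcs counts as maximum.

To form the \emph{residual network} $G^\flow$, delete the unit arcs used by $\flow$
and, for each $P\in\flow$, add a reversed copy of each arc of $P$. By the augmenting
path theorem, $\lambda_G>|\flow|$ if and only if $t$ is reachable from $s$ in
$G^\flow$. Hence in time $\Oh(k(n+m))$ one can find a maximum flow or learn that
$\lambda_G>k$. We need two more textbook facts.

\begin{lemma}\label{lem:res}
Let $\flow$ be an $st$-flow in $G$ and let $s\in X\subseteq V(G)$.
\begin{enumerate}[(i)]
\item If no arc of $G^\flow$ leaves $X$, then $X$ meets each $P\in\flow$ in a prefix
of $P$, and every arc of $\delta^+_G(X)$ is a unit arc used by $\flow$.
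\item If $t\notin X$ and $\delta^+_G(X)$ consists of unit arcs, then exactly
$|\delta^+_G(X)|-|\flow|$ arcs of $G^\flow$ leave $X$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) holds because $G^\flow$ contains the reverse of each flow path and all arcs
of $G$ except the used unit arcs. For (ii), suppose $\flow$ uses $q$ arcs of
$\delta^+_G(X)$. Each flow path leaves $X$ once more often than it enters $X$. So $X$
is left by $q-|\flow|$ reversed arcs and by $|\delta^+_G(X)|-q$ unused arcs.
\end{proof}

The \emph{$s$-side} of an $st$-cut $Z$ is the set $S$ of vertices reachable from $s$
in $G-Z$. The set $\delta^+_G(S)$ is an $st$-cut contained in $Z$, and $Z$ is a
\emph{star $st$-cut} if $Z=\delta^+_G(S)$. In particular, minimal cuts are star cuts.
A set $A\subseteq V(G)\times V(G)$ is \emph{compatible} with a star cut $Z$ if no arc
of $A$ leaves $S$. Then $Z$ is a star cut of $G+A$ with the same $s$-side.

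The next two notions are not needed for Theorem~\ref{thm:main}. The \emph{core}
$\core_G(Z)$ consists of the arcs of $Z$ whose head reaches $t$ in $G-Z$. Let $\wflow$
be a maximum flow in $G+A$. The pair $(A,\wflow)$ is \emph{compatible} with $Z$ if
$A$ is compatible with $Z$, the set $\core_{G+A}(Z)$ is a minimum $st$-cut of $G+A$,
and the arcs of $Z$ used by $\wflow$ are exactly those of $\core_{G+A}(Z)$. Such a
flow $\wflow$ is called \emph{witnessing}.

\subsection{Random separation and its derandomization}

A set $I\subseteq[n]$ \emph{separates} $j$ from $B$ if $j\in I$ and
$I\cap B=\emptyset$. A \emph{random index set} contains each element of $[n]$
independently with probability $1/(4k)$.

\begin{lemma}\label{lem:sep}
Let $n\ge2$, $j\in[n]$, and $B\subseteq[n]\setminus\{j\}$ with $|B|\le2k$. Put
$N=\lceil 2k\log_2 n\rceil$.
\begin{enumerate}[(i)]
\item A random index set separates $j$ from $B$ with probability at least $1/(8k)$.
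\item Some residue class modulo one of the first $N$ primes separates $j$ from $B$.
\end{enumerate}
\end{lemma}
\begin{proof}
The probability in (i) is at least $\frac1{4k}(1-\frac{2k}{4k})$. For (ii), the
positive integer $\prod_{i\in B}|i-j|$ is smaller than $n^{2k}\le2^N$, so one of the
first $N$ primes does not divide it. Take the class of $j$ modulo that prime.
\end{proof}

\section{Directed Flow-Augmentation}

Besides Theorem~\ref{thm:main}, we prove the following versions for star cuts, which
strengthen Theorems~3.1 and~3.2 of~\cite{KKPW1}. An \emph{augmentation} is a pair
$(A,\wflow)$ where $A\subseteq V(G)\times V(G)$ and $\wflow$ is a maximum $st$-flow in
$G+A$.

\begin{theorem}\label{thm:star}
Given $G,s,t,k$, one can sample an augmentation in time $k^{\Oh(1)}(n+m)$ so that it
is compatible with any fixed star $st$-cut of size at most $k$ with probability
$2^{-\Oh(k\log k)}$.
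\end{theorem}

\begin{theorem}\label{thm:star-det}
Given $G,s,t,k$, one can list $2^{\Oh(k\log k)}(\log n)^{\Oh(k)}$ augmentations, in
total time $2^{\Oh(k\log k)}(\log n)^{\Oh(k)}(n+m)$, so that each star $st$-cut of
size at most $k$ is compatible with one of them.
\end{theorem}

Theorem~\ref{thm:star-det} implies Theorem~\ref{thm:det}: if $Z$ is minimal in $G$ and
its subset $\core_{G+A}(Z)$ is an $st$-cut of $G+A$, then this subset is all of $Z$.

If $\lambda_G=0$, then every minimal cut and every core is empty, and we return
$A=\emptyset$ with the empty flow. So assume $\lambda_G\ge1$. We may also assume
$k\ge1$, since otherwise there is no cut to consider.

\subsection{Guides, layers, and pieces}\label{ss:guides}

A \emph{guide} is a sequence $Q=(u_1,\dots,u_\ell)$ of distinct vertices with $u_1=s$
and $u_\ell=t$. Consecutive vertices need not be adjacent.

Let $H=G+A$ for some $A$, with $\lambda_H$ finite, and let $\flow$ be a maximum flow
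in $H$. Fix a guide $Q=(u_1,\dots,u_\ell)$ and a path $P\in\flow$. Put
$X_0=\emptyset$ and $v_0=s$, and for $i\in[\ell]$ define
\begin{align*}
X_i&=\text{the set of vertices reachable from }\{u_1,\dots,u_i\}\text{ in }H^\flow,\\
v_i&=\text{the last vertex of $P$ that lies in }X_i.
\end{align*}
The sets $X_i$ are nested, so $s=v_0,v_1,\dots,v_\ell=t$ appear on $P$ in this order,
possibly with repetitions. We call $X_i\setminus X_{i-1}$ \emph{layer $i$}. If
$v_{i-1}\ne v_i$, we call $P[v_{i-1},v_i]$ \emph{piece $i$}. The pieces partition the
arcs of $P$. By Lemma~\ref{lem:res}(i), all vertices of piece $i$ after its first
vertex lie in layer $i$.

The algorithm has two operations. The first produces a set of arcs:
\[
\jump(Q,P)=\{(v_i,u_{i+1})\mid 1\le i<\ell\}.
\]
The second produces a guide. For $I\subseteq[n]$, the guide $\thin(Q,P,I)$ consists of
$s$, $t$, and the vertices of all pieces with index in $I$, each listed once, in their
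order along $P$.

\subsection{The algorithm}\label{ss:alg}

Start with $A=\emptyset$ and with a family $\guides$ that contains only the guide
$(s,t)$. Then perform at most $2k$ rounds. In each round, compute a maximum flow
$\flow$ in $H=G+A$, giving up if $\lambda_H>k$. Choose $Q\in\guides$, $P\in\flow$, and
one of the following three actions, independently and uniformly at random.
\begin{description}
\item[Jump.] Add the arcs of $\jump(Q,P)$ to $A$.
\item[Thin.] Draw a random index set $I$ and add $\thin(Q,P,I)$ to $\guides$.
\item[Stop.] Return $A$.
\end{description}
If no round stops, give up. To \emph{give up} is to return $\{(s,t)\}$.

The sets $X_1,\dots,X_\ell$ are found by a single graph search, resumed from
$u_1,\dots,u_\ell$ in turn. Each round adds fewer than $n$ arcs, so the total running
time is $\Oh(k^2(m+kn))$.

\subsection{Jumping and thinning}

For the analysis, fix a star $st$-cut $Z$ of $G$ with $|Z|\le k$. Let $S$ be its
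$s$-side and let $T=V(G)\setminus S$. In this subsection and the next, we consider a
round that starts with $A$ compatible with $Z$. Thus $Z=\delta_H^+(S)$ and
$1\le|\flow|=\lambda_H\le k$.

The \emph{$S$-prefix} of a guide is its longest prefix contained in $S$. In the next
two lemmas we use the notation of Section~\ref{ss:guides} for a pair $(Q,P)$, and
$(u_1,\dots,u_b)$ is the $S$-prefix of $Q$.

\begin{lemma}\label{lem:jump}
Adding $\jump(Q,P)$ to $H$ increases the maximum flow value. If all vertices of
$P[v_b,t]$ lie in $T$, then $\jump(Q,P)$ is compatible with $Z$.
\end{lemma}
\begin{proof}
The new residual network of $\flow$ is $H^\flow$ together with the added arcs. If $s$
reaches $u_1,\dots,u_i$ in it, where $i<\ell$, then $s$ reaches $v_i\in X_i$ and hence
$u_{i+1}$. By induction $s$ reaches $u_\ell=t$, so there is an augmenting path.

For the second statement, consider an arc $(v_i,u_{i+1})$. If $i<b$, its head is in
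$S$. If $i\ge b$, its tail lies on $P[v_b,t]$ and so is in $T$. In neither case does
it leave $S$.
\end{proof}

\begin{lemma}\label{lem:thin}
Suppose $v_b\in S$, and let $(y,y')$ be the first arc of $Z$ on $P[v_b,t]$. There are
$j\in[n]$ and $B\subseteq[n]\setminus\{j\}$ with $|B|\le2k$ such that, whenever $I$
separates $j$ from $B$, the guide $\thin(Q,P,I)$ contains $y$ and $y'$, and its
$S$-prefix ends at $y$.
\end{lemma}
\begin{proof}
We first show that at most $k$ of the layers $1,\dots,b$ meet $T$. Let $w\in T$ lie in
layer $i\le b$. Then $H^\flow$ has a path from $u_i$ to $w$. This path lies in $X_i$,
and it avoids $X_{i-1}$ because $w\notin X_{i-1}$. Since $u_i\in S$, layer $i$
contains both ends of a residual arc that leaves $S$. By Lemma~\ref{lem:res}(ii) there
are only $|Z|-|\flow|\le k$ such arcs, and the layers are disjoint.

Let $B$ be the set of indices $i\le b$ of pieces that meet $T$. By the previous
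paragraph, at most $k$ of these pieces contain a vertex of $T$ after their first
vertex. Each of the others starts in $T$, hence not at $s$, and so directly follows
one of those at most $k$ pieces. Thus $|B|\le2k$. Let $j$ be the index of the piece
containing the arc $(y,y')$. This arc lies on $P[v_b,t]$, so $j>b$ and $j\notin B$.

Suppose $I$ separates $j$ from $B$. The new guide contains $y$ and $y'$ consecutively,
and $y'\in T$. Let $w\ne s$ be a vertex of the guide not later than $y$. If $w$ is
strictly before $v_b$ on $P$, then $w$ lies in a piece $i\le b$ with $i\in I$, and
$i\notin B$ gives $w\in S$. Otherwise $w$ lies on $P[v_b,y]$, which starts in $S$ and
avoids $Z$, so again $w\in S$.
\end{proof}

\subsection{Three cases}

Let $U\subseteq S$ be the union of the $S$-prefixes of all guides in $\guides$, and
let $X$ be the set of vertices reachable from $U$ in $H^\flow$. Note that $s\in U$.
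For $P\in\flow$, let $x_P$ be the last vertex of $P$ in $X$. If $x_P\neq t$, let $e_P$
be the arc of $P$ with tail $x_P$.

Choose a guide $Q_P\in\guides$ whose $S$-prefix reaches $x_P$ in $H^\flow$. This
prefix reaches no later vertex of $P$, so
\begin{equation}\label{eq:best}
v_b=x_P\qquad\text{for the pair }(Q_P,P).
\end{equation}

\begin{lemma}\label{lem:cases}
At least one of the following holds.
\begin{enumerate}[(a)]
\item For some $P\in\flow$, all vertices of $P[x_P,t]$ lie in $T$.
\item For some $P\in\flow$, the arc $e_P$ exists and has both ends in $S$.
\item We have $S\subseteq X$ and $t\notin X$, and
$\delta^+_H(X)=\{e_P\mid P\in\flow\}$ is a minimum $st$-cut of $H$ contained in $Z$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose (a) and (b) fail. Then $t\notin X$, as otherwise any $P\in\flow$ would have
$x_P=t$ and satisfy (a). By Lemma~\ref{lem:res}(i), the arcs of $H$ leaving $X$ are
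exactly the arcs $e_P$, and these are unit arcs. They form an $st$-cut of size
$|\flow|$, which is therefore minimum.

Every vertex of $S$ is reachable from $s$ in $H$ by a path inside $S$. As (b) fails,
such a path uses no arc $e_P$, so it stays in $X$. Hence $S\subseteq X$. On each
$P\in\flow$, the vertices after $x_P$ are outside $X$ and thus in $T$. As (a) fails,
$x_P\in S$. So $e_P$ leaves $S$, that is, $e_P\in Z$.
\end{proof}

\subsection{Probability analysis}\label{ss:prob}

We measure progress by
\[
\Phi=\lambda_{G+A}+\bigl|\{e\in Z\mid\text{the tail of $e$ is in }U\}\bigr|.
\]
Neither term ever decreases, since $A$ and $\guides$ only grow. While $A$ is
compatible with $Z$, we have $1\le\Phi\le2k$. Call a round \emph{correct} if it keeps
$A$ compatible with $Z$ and increases $\Phi$, or if it stops while case (c) of
Lemma~\ref{lem:cases} holds.

\begin{lemma}\label{lem:prob}
With probability at least $(48k^3)^{-2k}$, the algorithm stops in a round in which $A$
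is compatible with $Z$ and case (c) holds.
\end{lemma}
\begin{proof}
Consider a round preceded only by correct rounds, and condition on all earlier
choices. As $|\guides|\le2k$ and $|\flow|\le k$, each combination of a guide, a path,
and an action is chosen with probability at least $1/(6k^2)$.
\begin{itemize}
\item If (a) holds for $P$, then Jump with $(Q_P,P)$ is correct, by~\eqref{eq:best}
and Lemma~\ref{lem:jump}.
\item If (b) holds for $P$, then by~\eqref{eq:best} Lemma~\ref{lem:thin} applies to
$(Q_P,P)$ and gives an arc $(y,y')\in Z$, an index $j$, and a set $B$. Since
$e_P\notin Z$, the vertex $y$ is strictly after $x_P$, so $y\notin X\supseteq U$. If
$I$ separates $j$ from $B$, then Thin with $(Q_P,P)$ adds $y$ to $U$ and is correct.
By Lemma~\ref{lem:sep}(i), such an $I$ is drawn with probability at least $1/(8k)$.
\item If (c) holds, then Stop is correct.
\end{itemize}
So the round is correct with probability at least $1/(48k^3)$. Hence all performed
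rounds are correct with probability at least $(48k^3)^{-2k}$. In that event $\Phi$
increases at most $2k-1$ times, so one of the $2k$ rounds stops.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $Z$ be minimal. In the event of Lemma~\ref{lem:prob}, $Z$ contains a minimum
$st$-cut of $G+A$. That set is also an $st$-cut of $G$, so it equals $Z$.
\end{proof}

\subsection{The witnessing flow}\label{ss:witness}

For a general star cut, the flow paths may still use arcs of $Z$ outside the core.
Thinning each path once more removes these arcs.

\begin{proof}[Proof of Theorem~\ref{thm:star}]
Extend Stop as follows. For each $P\in\flow$ independently, choose $Q\in\guides$
uniformly, draw a random index set $I$, and compute $\thin(Q,P,I)$ with respect to $H$
and $\flow$. Turn this sequence into a path $\widehat P$: join two consecutive
vertices by the arc of $P$ if they are consecutive on $P$, and by a new arc of
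infinite capacity otherwise. Let $A'$ be the set of all new arcs. Then
$\wflow=\{\widehat P\mid P\in\flow\}$ is a flow in $H+A'$. Return $(A\cup A',\wflow)$
if this flow is maximum, and give up otherwise. Whenever the algorithm gives up, it
returns $\{(s,t)\}$ with the flow consisting of this one arc. Thus the output is always
an augmentation, and the running time is still $\Oh(k^2(m+kn))$.

Assume the event of Lemma~\ref{lem:prob}. For each $P\in\flow$ we have $e_P\in Z$, so
Lemma~\ref{lem:thin} applies to $(Q_P,P)$ with $(y,y')=e_P$. With probability at least
$(2k\cdot8k)^{-k}$, for every $P$ we choose $Q_P$ and a set $I$ as in that lemma. Then
$\widehat P$ runs inside $S\subseteq X$, traverses $e_P$, and continues inside
$V(G)\setminus X\subseteq T$.

Consequently no arc of $A'$ leaves $S$ or $X$. So $A\cup A'$ is compatible with $Z$,
and $C=\{e_P\mid P\in\flow\}=\delta^+_{H+A'}(X)$ is an $st$-cut of $H+A'$ of size
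$|\wflow|$. Hence $C$ is minimum and $\wflow$ is maximum. The arcs of $Z$ used by
$\wflow$ are exactly those of $C$.

It remains to check that $C=\core_{H+A'}(Z)$. The head of $e_P$ reaches $t$ along
$\widehat P$ without using $Z$. An arc of $Z\setminus C$ has its tail in
$S\subseteq X$ and does not leave $X$. So its head is in $X$, and cannot reach $t$
without using $C\subseteq Z$. The output is therefore compatible with $Z$ with
probability at least $(48k^3)^{-2k}(16k^2)^{-k}$.
\end{proof}

\subsection{Branching analysis}

\begin{proof}[Proof of Theorem~\ref{thm:star-det}]
Let $\mathcal F$ consist of all residue classes in $[n]$ modulo the first
$N=\lceil2k\log_2n\rceil$ primes. By Chebyshev's bound the $N$-th prime is
$\Oh(N\log N)$, so $|\mathcal F|=N^{\Oh(1)}$. Run the algorithm of
Section~\ref{ss:witness} with every possible sequence of choices, letting each index
set range over $\mathcal F$, and list all outputs.

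The analysis only ever asks an index set to separate one index from at most $2k$
others. By Lemma~\ref{lem:sep}(ii), some member of $\mathcal F$ does so. Hence for
each $Z$ some run returns a compatible pair. The number of runs is at most
\[
(6k^2|\mathcal F|)^{2k}\,(2k|\mathcal F|)^{k}=N^{\Oh(k)}
=2^{\Oh(k\log k)}(\log n)^{\Oh(k)},
\]
and each takes time $k^{\Oh(1)}(n+m)$.
\end{proof}

\section{Applications}

For completeness we derive Corollary~\ref{cor:weighted}, using the reduction
of~\cite{KKPW1}.

\begin{proof}[Proof of Corollary~\ref{cor:weighted}]
Let $\omega$ be the weight function and let $M$ exceed the total weight of all arcs.
For each set $A$ from Theorem~\ref{thm:det} with $\lambda_{G+A}\le k$, give each
original arc $e$ capacity $M+\omega(e)$ and find an $st$-cut of minimum capacity in
$G+A$. This is a lightest cut among those of minimum cardinality. Accept if one of the
cuts found has weight at most $W$.

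Every cut found is an $st$-cut of $G$ with at most $k$ arcs. Conversely, if there is a
solution, then there is one that is a minimal cut $Z$. For some $A$ it is a minimum
cut of $G+A$, and the cut found for this $A$ is no heavier than $Z$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AYZ} N. Alon, R. Yuster, and U. Zwick.
Color-coding. \emph{J. ACM} 42(4), 1995.

\bibitem{ASW} A. Anand, T. Saranurak, and B. Wang.
Strong connectivity oracle for multiple failures via rooted flow-augmentation.
arXiv:2611.10191, 2026.

\bibitem{Banik} A. Banik, F. V. Fomin, P. A. Golovach, T. Inamdar, S. Jana, and
S. Saurabh. Cuts in graphs with matroid constraints. arXiv:2406.19134, 2024.

\bibitem{CCC} L. Cai, S. M. Chan, and S. O. Chan.
Random separation: a new method for solving fixed-cardinality optimization problems.
\emph{IWPEC}, 2006.

\bibitem{CLL} J. Chen, Y. Liu, and S. Lu.
An improved parameterized algorithm for the minimum node multiway cut problem.
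\emph{Algorithmica} 55(1), 2009.

\bibitem{FKS} M. L. Fredman, J. Koml\'os, and E. Szemer\'edi.
Storing a sparse table with $O(1)$ worst case access time. \emph{J. ACM} 31(3), 1984.

\bibitem{Hatzel} M. Hatzel, L. Jaffke, P. T. Lima, T. Masa\v{r}\'ik, M. Pilipczuk,
R. Sharma, and M. Sorge. Fixed-parameter tractability of Directed Multicut with three
terminal pairs parameterized by the size of the cutset: twin-width meets
flow-augmentation. \emph{SODA}, 2023.

\bibitem{KKPW1} E. J. Kim, S. Kratsch, M. Pilipczuk, and M. Wahlstr\"om.
Flow-augmentation I: Directed graphs. arXiv:2111.03450. Preliminary version in
\emph{STOC}, 2022.

\bibitem{KKPW2} E. J. Kim, S. Kratsch, M. Pilipczuk, and M. Wahlstr\"om.
Flow-augmentation II: Undirected graphs. \emph{ACM Trans. Algorithms} 20(2), 2024.
arXiv:2007.09018.

\bibitem{KKPW3} E. J. Kim, S. Kratsch, M. Pilipczuk, and M. Wahlstr\"om.
Flow-augmentation III: Complexity dichotomy for Boolean CSPs parameterized by the
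number of unsatisfied constraints. \emph{SODA}, 2023.

\bibitem{weighted} E. J. Kim, T. Masa\v{r}\'ik, M. Pilipczuk, R. Sharma, and
M. Wahlstr\"om. On weighted graph separation problems and flow-augmentation.
arXiv:2208.14841, 2022.

\bibitem{Kundu} M. Kundu, S. Nandi, A. Rai, Sahiba, S. Saurabh, and R. Saxena.
Parameterized algorithms for obstruction hitting with exact weight constraint.
arXiv:2612.00751, 2026.

\bibitem{Marx} D. Marx.
Parameterized graph separation problems. \emph{Theoret. Comput. Sci.} 351(3), 2006.

\end{thebibliography}
\end{document}
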